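\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\begin{document}

\title{The optimal modulus of continuity of small balls along geodesics under a lower Ricci curvature bound}
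\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colding and Naber proved that on an $n$-manifold with a lower Ricci curvature bound, balls of a fixed radius centered in the interior of a minimizing geodesic vary H\"older continuously in the Gromov--Hausdorff distance. We find the optimal modulus of continuity, up to a dimensional constant, in every dimension other than three. It is $\tau^{1/(n-1)}$ for $n=2$ and $n\geq 5$, and $\tau^{1/3}|\log\tau|^{2/3}$ for $n=4$. In particular the exponent $\frac12$, which governs the infinitesimal version of the estimate, fails for the Gromov--Hausdorff distance when $n\geq4$. For $n=3$ we show that the best exponent lies between $\frac25$ and $\frac12$. The upper bounds pass to limit spaces and their tangent cones.
\end{abstract}

\section{Introduction}

We first state the main estimate and its version for limit spaces. We then describe the examples that match it, and end the introduction with a sketch of the proof.

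\subsection{The optimal modulus of continuity}

Let $M^n$, $n\geq2$, be a complete connected manifold with
\begin{equation}\label{e:ric}
\Ric_M\geq-(n-1)\,,
\end{equation}
and let $\gamma:[0,\ell]\to M$ be a unit speed minimizing geodesic. The main theorem of Colding and Naber, \cite[Theorem 1.1]{CN}, says that away from the ends of $\gamma$, and for all small $r$,
\[
d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(t))\big)\leq C\,r\,|s-t|^{\alpha(n)}\,.
\]
The exponent recorded at the end of their proof is $\frac{1}{2(1+2n)}$. They also show that Jacobi fields, and most points of the balls, behave as if the exponent were $\frac12$, and they give examples that exclude every exponent larger than $\frac12$. Kapovitch and Li, \cite{KL}, found almost isometric bi-Lipschitz maps between subsets of almost full measure of the two balls. Deng, \cite{D}, extended the theorem to $\mathrm{RCD}(K,N)$ spaces, with a slightly corrected exponent. None of these works determines the best exponent.

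For $\tau>0$ set
\begin{equation}\label{e:omega}
\omega_n(\tau)=
\begin{cases}
\tau & n=2\,,\\
\tau^{2/5} & n=3\,,\\
\tau^{1/3}\,(2+|\log\tau|)^{2/3} & n=4\,,\\
\tau^{1/(n-1)} & n\geq5\,.
\end{cases}
\end{equation}

\begin{theorem}\label{t:main}
(Modulus of continuity of balls along a geodesic).
There is a constant $C(n)$ such that if $0<L\leq1$ and $L\leq s<t\leq\ell-L$, then for every $r>0$
\begin{equation}\label{e:main}
d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(t))\big)\leq C\,r\,\omega_n\!\left(\frac{|s-t|}{L}\right).
\end{equation}
\end{theorem}

Here $d_{GH}$ is half the infimum of the distortions of correspondences. The correspondences that we construct match the two centers, so (\ref{e:main}) also holds for the pointed distance. No lower volume bound is assumed.

\subsection{Limit spaces and tangent cones}

Let $M_\infty$ be a pointed Gromov--Hausdorff limit, possibly collapsed, of $n$-manifolds satisfying (\ref{e:ric}).

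\begin{corollary}\label{c:limit}
Theorem \ref{t:main} holds for every minimizing geodesic of $M_\infty$. In particular, if $Y_s$ and $Y_t$ are tangent cones at $\gamma(s)$ and $\gamma(t)$ obtained from the same sequence of rescalings, then the unit balls about their base points satisfy
\[
d_{GH}(B_1Y_s,B_1Y_t)\leq C(n)\,\omega_n(|s-t|/L)\,.
\]
\end{corollary}

\begin{proof}
Geodesics in $M_\infty$ do not branch, by \cite{D}. So the restriction of $\gamma$ to $[L/2,\ell-L/2]$ is the only minimizing geodesic between its endpoints, and is therefore a limit of minimizing geodesics in the approximating manifolds. Apply Theorem \ref{t:main} to these with $L/3$ in place of $L$ and pass to the limit. For the second claim divide by $r$ and let $r\to0$ along the given sequence.
\end{proof}

\subsection{Examples}

When $n=2$ the linear modulus cannot be improved. A better one would imply, by subdivision, that all unit balls along a line are isometric, and this is false in a hyperbolic cusp. In higher dimensions we prove the following, for the unpointed distance.

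\begin{theorem}\label{t:sharp}
(Optimality).
Let $n\geq3$. For every sufficiently small $\tau>0$ and every $r$ sufficiently small depending on $\tau$, there is a complete $M^n$ with $\Ric\geq-1$ containing a line $\gamma$ such that
\[
d_{GH}\big(B_r(\gamma(0)),B_r(\gamma(\tau))\big)\geq \frac{r}{C(n)}\cdot
\begin{cases}\tau^{1/2}& n=3\,,\\ \omega_n(\tau)& n\geq4\,.\end{cases}
\]
\end{theorem}

Thus for $n\neq3$ the modulus in Theorem \ref{t:main} is optimal, and the supremum of the admissible H\"older exponents is $\frac1{n-1}$. This supremum is attained except when $n=4$. There is no conflict with the exponent $\frac12$ of \cite{CN}, because in our examples the geometry changes on a set of very small measure.

In dimension three our two bounds do not meet. We expect the lower one to be correct.

\begin{conjecture}
For $n=3$, Theorem \ref{t:main} holds with $\tau^{1/2}$ in place of $\omega_3(\tau)$.
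\end{conjecture}

The examples are collapsed and concern balls of positive radius. We make no claim of optimality for tangent cones, or under a lower volume bound.

\subsection{Outline of the proof of Theorem \ref{t:main}}

Rescale so that $r=1$, write $\tau=|s-t|/L$, and let $\rho$ be the distortion that we are aiming for. As in \cite{CN}, we smooth the distance to an endpoint by the heat flow and obtain a function $h$ whose hessian is small in $L^2$ near $\gamma$. As in \cite{KL}, we map one ball to the other by the flow $\Phi$ of $\nabla h$. An induction on scales, due to Colding--Naber and Kapovitch--Wilking \cite{KW}, shows that $\Phi$ is Lipschitz on a good set. Three further steps produce the optimal modulus.

First, a good trajectory crosses a ball of radius $\sigma\geq\rho$ in time $O(\sigma)$. The strain $G$ of the flow therefore satisfies $\fint_{B_\sigma}G^2\leq C\tau\sigma^{1-n}$, which is one power of $\sigma$ better than volume comparison gives. It follows that the good set is $C\tau^{1/(n-1)}$-dense.

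Second, we must turn an $L^2$ bound on the strain into a bound on the distance between two given points. Averaging over geodesics between two $\rho$-balls, as in the segment inequality, is too wasteful here. Instead we move a heat kernel measure of variable width $w(s)$ along the geodesic joining the points. By the Bakry--Ledoux inequality, varying the width costs only $\int (w')^2$ in length. This use of that inequality is the one behind Kuwada's space-time Wasserstein estimate, \cite{K}; compare also the families of curves used on a fixed smooth background in \cite{Al}.

Third, we show that the strain collected by the moving measure is at most $C(\tau\int w^{2-n})^{1/2}$. The difficulty is that the geodesic may run alongside the trajectories. This is compensated by the fact that the flow hardly stretches its own direction. The modulus $\omega_n$ is what results from balancing
\[
\rho+\int (w')^2\,ds+\Big(\tau\int w^{2-n}\,ds\Big)^{1/2}
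\]
over widths $w$ that are comparable to $\rho$ at the two endpoints.

Section \ref{s:heat} contains the heat flow estimates, Section \ref{s:GH} the proof of Theorem \ref{t:main}, and Section \ref{s:examples} the proof of Theorem \ref{t:sharp}.

\section{Heat flow approximations of distance functions}\label{s:heat}

We start with a normalization that stays in force through Section \ref{s:GH}. Put
\[
\tau=\frac{t-s}{L}\,,\qquad \kappa=\frac rL\,,\qquad T=\frac{t-s}{r}\,,\qquad \rho=A\,\omega_n(\tau)\,,
\]
where $A=A(n)$ is large. Note that $\tau=\kappa T$. After dividing distances by $r$ and reparametrizing, we have $\Ric\geq-K$ with $K=(n-1)\kappa^2$, and $\gamma$ is minimizing on $[-\kappa^{-1},T+\kappa^{-1}]$. We must prove
\begin{equation}\label{e:goal}
d_{GH}\big(B_1(\gamma(0)),B_1(\gamma(T))\big)\leq C\rho\,.
\end{equation}
The left side is at most $C\min\{1,T\}$. So we may assume that $\rho\leq T$ and that $\rho\leq\rho_0$ for a small $\rho_0(n)$. Then $\tau\leq\rho/A$ and
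\begin{equation}\label{e:small}
\kappa\leq\tau/\rho\leq A^{-1}\,,\qquad\text{and}\qquad \tau\rho^{-2}\leq\tau\rho^{1-n}\leq A^{-2}\quad\text{if }n\geq3\,.
\end{equation}
From here on $C$ denotes constants that depend only on $n$, and not on $A$ or $\rho_0$. We write $U_R$ for the $R$-neighborhood of $\gamma([0,T])$. The letters $s,t$ are now free for other uses.

\subsection{Moving heat kernels and a barrier estimate}

Let $P_t$ be the heat semigroup. We use three standard facts. First, the Gaussian bounds that follow from \cite{LY}, together with volume comparison, give for $f\geq0$ and $0<w\leq3$
\begin{equation}\label{e:gauss}
C^{-1}\fint_{B_{200w}(x)}f\ \leq\ P_{w^2}f(x)\ \leq\ C\sum_{k\geq0}e^{-2^k}\fint_{B_{2^kw}(x)}f\,.
\end{equation}
Second, by \cite{LY} a positive solution $f_t$ of the heat equation on $M$ satisfies, for $t\leq3$ and $d(x,y)\leq200\sqrt t$,
\begin{equation}\label{e:LY}
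\Delta f_t\geq-Cf_t/t\,,\qquad f_t(y)\leq Cf_{2t}(x)\,.
\end{equation}
Third, the Bakry--Ledoux inequality (\cite{BL}, \cite{W}; see also \cite[(1.2)]{K}) gives for every Lipschitz function $f$
\begin{equation}\label{e:BL}
|\nabla P_tf|^2+\frac{2t}{n}\,(\Delta P_tf)^2\leq e^{2Kt}\,P_t|\nabla f|^2\,.
\end{equation}
We apply the last inequality in the following dual form, cf.\ \cite{K}.

\begin{lemma}\label{l:velocity}
Let $c$ be a unit speed geodesic, let $w$ be a positive function, and define probability measures $\mu_s$ by $\int f\,d\mu_s=P_{w(s)^2}f(c(s))$. Wherever $w$ is differentiable there is a vector field $V_s\in L^2(\mu_s)$ such that, for all Lipschitz $f$,
\[
\frac{d}{ds}\int f\,d\mu_s=\int\langle\nabla f,V_s\rangle\,d\mu_s\,,\qquad
\int|V_s|^2d\mu_s\leq\Lambda(s):=e^{2Kw^2}\big(1+2n(w')^2\big)\,.
\]
\end{lemma}

\begin{proof}
The derivative equals $\langle\nabla P_{w^2}f,\dot c\rangle+2ww'\Delta P_{w^2}f$. By Cauchy--Schwarz and (\ref{e:BL}), its square is at most $\Lambda\int|\nabla f|^2d\mu_s$. So it is a bounded linear functional of $\nabla f\in L^2(\mu_s)$, and we take $V_s$ to be its Riesz representative.
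\end{proof}

The next lemma is the barrier argument of Abresch and Gromoll, \cite{AG}. It will be used on both $M$ and $M\times M$.

\begin{lemma}\label{l:AG}
On a complete connected manifold of dimension $m\geq3$ with $\Ric\geq-(m-1)$, let $0<a\leq R\leq1$ and $\lambda\geq0$. Suppose that $f\geq0$ is continuous and that $\Delta f\leq\lambda$ on $B_{2R}(z)$ in the sense of distributions. Then
\[
\min_{\bar B_a(z)}f\leq C(m)\,(R/a)^{m-2}\Big(\min_{\bar B_R(z)}f+\lambda R^2\Big)\,.
\]
\end{lemma}

\begin{proof}
Let $\Theta(s)=\int_s^{2R}\int_{s'}^{2R}(\sinh s''/\sinh s')^{m-1}ds''ds'$. Then $\Theta(R)\geq R^2/2$ and $\Theta(a)\leq CR^ma^{2-m}$. By Laplacian comparison, $\Delta\Theta(d_z)\geq1$ on $B_{2R}(z)\setminus\{z\}$. Put $\lambda'=\min_{\bar B_a(z)}f/\Theta(a)$. If $\lambda'\leq\lambda$ we are done. Otherwise $f-\lambda'\Theta(d_z)$ is superharmonic on $B_{2R}(z)\setminus\bar B_a(z)$ and nonnegative on its boundary. Hence $f\geq\lambda'\Theta(R)$ on $\bar B_R(z)$, which bounds $\lambda'$ as required.
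\end{proof}

\subsection{The approximating functions}

Let $p=\gamma(-\kappa^{-1})$ and $q=\gamma(T+\kappa^{-1})$. Let $\zeta(s)=\kappa s^2+\frac1{4\kappa}$ for $s\leq\frac1{2\kappa}$ and $\zeta(s)=s$ otherwise, and set
\[
b=\zeta(d_p)-\kappa^{-1}\,,\qquad b^+=T+\kappa^{-1}-\zeta(d_q)\,,\qquad I_0=\Big[-\frac1{2\kappa},\frac1{2\kappa}\Big]\supset[-1,T+1]\,.
\]
Both functions are $1$-Lipschitz, $b\geq b^+$, and $b(\gamma(u))=b^+(\gamma(u))=u$ for $u\in I_0$. Laplacian comparison gives $\Delta b\leq C\kappa$ and $\Delta b^+\geq-C\kappa$ on all of $M$, as distributions.

The first two statements below are the estimates of \cite[Section 2]{CN} in our normalization. The last two concern balls much smaller than the smoothing scale. We prove all four together.

\begin{proposition}\label{p:approx}
Let $n\geq3$. For each $0<\sigma\leq1$ there is a smooth $1$-Lipschitz function $h^\sigma$ on $M$ such that:
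\begin{enumerate}
\item $|\Delta h^\sigma|\leq C\kappa$ on $B_{200\sigma}(\gamma(u))$ for $-1\leq u\leq T+1$.
\item $\int_{-1}^{T+1}\fint_{B_{200\sigma}(\gamma(u))}|\Hess h^\sigma|^2\,du\leq C\kappa$.
\item $\int_{-1}^{T+1}\fint_{B_{200w}(\gamma(u))}|\nabla h^\sigma-\nabla b|^2\,du\leq C\kappa\sigma^2$ for every $0<w\leq\sigma$.
\item For $h=h^1$, $\phi=1-|\nabla h|^2$, $z\in U_{100}$ and $0<w\leq1$,
\[
|P_{w^2}h-h|(z)\leq C\kappa w^2\,,\qquad \fint_{B_w(z)}\phi\leq C\kappa\,w^{2-n}\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Pairing with the heat kernel gives $\Delta P_tb\leq C\kappa$ and $\Delta P_tb^+\geq-C\kappa$. So at $\gamma(u)$, $u\in I_0$,
\begin{equation}\label{e:sandwich}
u-C\kappa t\leq P_tb^+\leq P_tb\leq u+C\kappa t\,.
\end{equation}
Applying (\ref{e:LY}) to $P_t(b-b^+)$ we get $\Delta P_t(b-b^+)\geq-C\kappa$ on $B_{200\sqrt t}(\gamma(u))$. Hence
\begin{equation}\label{e:lap}
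|\Delta P_tb|\leq C\kappa\quad\text{on }B_{200\sqrt t}(\gamma(u))\,,\qquad u\in I_0\,,\ t\leq3\,.
\end{equation}

Let $h_t=e^{-Kt}P_tb$ and $\phi_t=1-|\nabla h_t|^2$. Then $\phi_t\geq0$ by (\ref{e:BL}), and $(\partial_t-\Delta)\phi_t\geq2|\Hess h_t|^2$ by Bochner's formula. The maximum principle on an exhaustion of $M$ gives, for $t_1<t_2$,
\begin{equation}\label{e:duhamel}
\phi_{t_2}\geq P_{t_2-t_1}\phi_{t_1}+2\int_{t_1}^{t_2}P_{t_2-t}|\Hess h_t|^2\,dt\,.
\end{equation}
By (\ref{e:sandwich}) we have $|h_t(\gamma(u))-u|\leq C\kappa t$ on $I_0$, and so
\begin{equation}\label{e:defect}
\int_{I_0}\phi_t(\gamma(u))\,du\leq2\int_{I_0}\big(1-\langle\nabla h_t,\dot\gamma\rangle\big)\,du\leq C\kappa t\,.
\end{equation}
Combining (\ref{e:gauss}), (\ref{e:duhamel}) and (\ref{e:defect}), with $t_2=3\sigma^2$, yields
\[
\int_{\sigma^2}^{2\sigma^2}\int_{I_0}\fint_{B_{200\sigma}(\gamma(u))}|\Hess h_t|^2\,du\,dt\leq C\kappa\sigma^2\,.
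\]
Thus (1) and (2) hold for $h^\sigma=h_{t(\sigma)}$ with a suitable $t(\sigma)\in[\sigma^2,2\sigma^2]$.

For (3), apply Lemma \ref{l:velocity} to $\gamma$ with constant width $w$. If $f$ is $b$ or $h^\sigma$, then
\[
\int|\nabla f-V_u|^2d\mu_u\leq1+e^{2Kw^2}-2\,\frac{d}{du}P_{w^2}f(\gamma(u))\,.
\]
By (\ref{e:sandwich}), the integral of the right side over $I_0$ is at most $C\kappa\sigma^2$. The triangle inequality and (\ref{e:gauss}) give (3).

The first part of (4) follows from (\ref{e:lap}). For the second, note that $\Delta P_tb$ solves the heat equation. So (\ref{e:lap}) and the interior gradient estimate for bounded solutions, \cite{SZ}, give $|\nabla\Delta P_tb|\leq C\kappa$ on $U_{150}$ for $1\leq t\leq3$. Consequently $|\partial_t\phi_t|\leq C\kappa$ and $\Delta\phi_t\leq C\kappa$ there. Now let $t=t(1)$, so that $\phi=\phi_t$. By (\ref{e:defect}) there is a point of $\gamma$ within distance $101$ of $z$ at which $\phi_{2t}\leq C\kappa$. Then (\ref{e:duhamel}) and (\ref{e:gauss}) give $\fint_{B_1(z)}\phi\leq C\kappa$. Lemma \ref{l:AG} produces $x\in\bar B_w(z)$ with $\phi(x)\leq C\kappa w^{2-n}$. Finally,
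\[
\fint_{B_w(z)}\phi\leq CP_{w^2}\phi_t(x)\leq C\phi_{t+w^2}(x)\leq C\phi(x)+C\kappa w^2\,.\qedhere
\]
\end{proof}

\section{Construction of the Gromov--Hausdorff approximation}\label{s:GH}

Until Subsection \ref{ss:proof} we assume $n\geq3$. We write $X=\nabla h$ and $H=\Hess h$, and let $\Phi_u$ be the flow of $X$. Our approximation will be the restriction of $\Phi_T$ to a suitable subset.

\subsection{Vector fields that follow a curve}

Here we arrange the inductions on scales of \cite[Section 3.3]{CN} and \cite[Lemma 3.7]{KW} (see also \cite{KL}) so that one lemma covers both. Fix $\eta=\eta(n)>0$ such that $\Vol B_{\sigma/2}(z)\geq3\eta\Vol B_{3\sigma/2}(z)$ for all $z$ and all $\sigma\leq10$.

\begin{definition}
Let $c:I\to M$ be a curve on a compact interval and let $0<\sigma\leq10$. A vector field $Z$ is \emph{admissible at scale $\sigma$} if it is smooth, with $|I|\,|\dv Z|\leq1$, near the closure of $\bigcup_uB_{4\sigma}(c(u))$. It \emph{follows $c$ at scale $\sigma$} if in addition, for each $u_0\in I$, there is a set $S\subset B_\sigma(c(u_0))$ of relative volume at least $1-\eta$ with this property: every integral curve $x_u$ with $x_{u_0}\in S$ satisfies $x_u\in B_{2\sigma}(c(u))$ for all $u\in I$.
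\end{definition}

The property passes to subintervals. The Jacobian of the flow along these integral curves lies in $[e^{-1},e]$. So if $Z$ follows $c$ at scale $\sigma$, then
\begin{equation}\label{e:vol}
\Vol B_\sigma(c(u))\leq C\Vol B_\sigma(c(u'))\qquad\text{for all }u,u'\in I\,.
\end{equation}
If $Z$ follows both $c_1$ and $c_2$ at scale $\sigma$, then
\begin{equation}\label{e:close}
d(c_1(u_0),c_2(u_0))\leq\sigma\ \text{ for some }u_0\quad\Longrightarrow\quad d(c_1(u),c_2(u))\leq4\sigma\ \text{ for all }u\,,
\end{equation}
because the two sets $S$ intersect by the choice of $\eta$.

\begin{lemma}\label{l:step}
There is $\epsilon=\epsilon(n)\in(0,\frac12)$ for which the following hold.
\begin{enumerate}
\item Let $c$ be an integral curve of a field $Z$ that is smooth near $c$. If $|I|\,|\dv Z|<1$ on $c$ and $\int_I|\nabla Z|(c(u))\,du\leq\epsilon$, then $Z$ follows $c$ at all sufficiently small scales.
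\item Let $Z$ be admissible at scale $\sigma$, let $Z'$ follow $c$ at scale $\sigma/10$, and suppose that
\begin{equation}\label{e:step}
\int_I\Big(\fint_{B_{4\sigma}(c(u))}|\nabla Z|+\frac1\sigma\fint_{B_{\sigma/5}(c(u))}|Z-Z'|\Big)\,du\leq\epsilon\,.
\end{equation}
Then $Z$ follows $c$ at scale $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the differential of the flow between any two points of $c$ has norm at most $e^\epsilon<2$, and the claim follows by compactness.

For (2), fix $u_0$ and let $S'$ be the set for $Z'$. By (\ref{e:vol}) and doubling, $\Vol S'$ and the volumes of all balls in (\ref{e:step}) are comparable to $v_0=\Vol B_\sigma(c(u_0))$. Let $\Omega$ be the set of $x\in B_\sigma(c(u_0))$ whose $Z$-trajectory $x_u$ leaves $B_{2\sigma}(c(u))$ at some time. Let $I_x$ be the maximal interval about $u_0$ on which it stays inside. For $y\in S'$ let $y_u$ be its $Z'$-trajectory. If $x\in\Omega$, then $d(x_u,y_u)$ changes on $I_x$ by at least $1.8\sigma-1.1\sigma$. For almost every $(x,y,u)$, the first variation formula gives
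\[
\Big|\frac d{du}d(x_u,y_u)\Big|\leq\int_{\overline{x_uy_u}}|\nabla Z|+|Z-Z'|(y_u)\,.
\]
Integrate over $u\in I_x$ and $(x,y)\in\Omega\times S'$, and change variables by the two flows. The segment inequality, \cite[Theorem 2.11]{ChC}, states that $\int_{B_{2\sigma}\times B_{2\sigma}}\int_{\overline{xy}}f\leq C\sigma\Vol(B_{2\sigma})\int_{B_{4\sigma}}f$ for $f\geq0$. With (\ref{e:step}) it gives $0.7\sigma\Vol\Omega\,\Vol S'\leq C\epsilon\sigma v_0^2$. So $\Vol\Omega\leq\eta v_0$ if $\epsilon$ is small.
\end{proof}

Put $v=\Vol B_1(\gamma(0))$. The next lemma is what keeps the centers of our two balls matched to within $C\rho$.

\begin{lemma}\label{l:gamma}
We have
\begin{equation}\label{e:tube}
\int_{U_{100}}|H|^2\leq C\kappa v\,,\qquad \Vol B_\sigma(z)\geq C^{-1}\sigma^nv\quad\text{for }z\in U_{100},\ \sigma\leq40\,.
\end{equation}
Moreover, $X$ follows $\gamma|_{[0,T]}$ at every scale $\sigma\in[\rho,10]$.
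\end{lemma}

\begin{proof}
The functions $b$ and $b^+$ are smooth near $\gamma([0,T])$, and $b-b^+$ attains its minimum on $\gamma$. So $|\Delta b|\leq C\kappa$ on $\gamma([0,T])$. Integrating the Riccati inequality $\frac d{du}\Delta b+|\Hess b|^2\leq K$ along $\gamma$ gives $\int_0^T|\Hess b|^2\leq C\kappa$. Hence $\int_0^T|\Hess b|\leq C\sqrt\tau$, and $\nabla b$ follows $\gamma$ at all small scales.

Take $Z=\nabla h^\sigma$, and let $Z'$ be $\nabla b$ or $\nabla h^{\sigma/10}$. By Proposition \ref{p:approx} and Cauchy--Schwarz, $Z$ is admissible and the left side of (\ref{e:step}) is at most $C\sqrt\tau$. By induction $\nabla h^\sigma$ follows $\gamma$ at scale $\sigma$, for every $\sigma\leq1$. Now (\ref{e:tube}) follows from (\ref{e:vol}), volume comparison and Proposition \ref{p:approx}(2).

Let $\rho\leq\sigma\leq10$. A point lies in $B_{4\sigma}(\gamma(u))$ for a set of $u$ of measure at most $8\sigma$. So by (\ref{e:tube}) and (\ref{e:small}),
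\[
\int_0^T\fint_{B_{4\sigma}(\gamma(u))}|H|\,du\leq C(T\kappa\sigma^{1-n})^{1/2}\leq C/A\,.
\]
If $\sigma<10\rho$, apply Lemma \ref{l:step}(2) with $Z=X$ and $Z'=\nabla h^{\sigma/10}$. By Proposition \ref{p:approx}(3), the second term of (\ref{e:step}) is at most $C\sqrt\tau/\rho\leq C/A$. The larger scales follow by induction with $Z=Z'=X$.
\end{proof}

\subsection{Stopped trajectories and the strain}

Let $\cM(x)=\sup_{\sigma\leq40}\fint_{B_\sigma(x)}|H|$. This function is continuous and $\cM\geq|H|$. The $L^2$ maximal inequality and (\ref{e:tube}) give
\begin{equation}\label{e:max}
\int_{U_{21}}\cM^2\leq C\kappa v\,.
\end{equation}
Let $B=B_5(\gamma(0))$. For $x\in B$, let $T_x$ be the largest time in $[0,T]$ such that
\[
G(x):=\int_0^{T_x}\cM(\Phi_ux)\,du\leq\epsilon\,.
\]
We call $\beta(u)=\Phi_ux$, $0\leq u\leq T_x$, a \emph{stopped trajectory}. Set $G=\epsilon$ outside $B$. The \emph{good set} $E=\{G<\epsilon\}$ is an open subset of $B$, and $T_x=T$ on $E$.

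\begin{lemma}\label{l:traj}
Let $\beta$ be a stopped trajectory.
\begin{enumerate}
\item $d(\beta(u),\gamma(u))\leq20$, and $X$ follows $\beta$ at every scale $\sigma\leq10$.
\item For $\rho\leq a\leq\frac12$ and any two times $u_1,u_2$,
\[
|h(\beta(u_2))-h(\beta(u_1))|\geq(1-C\kappa a^{2-n})\,|u_2-u_1|-4a\,,\qquad\text{where }\ C\kappa a^{2-n}\leq\tfrac12\,.
\]
\item $\beta$ spends time at most $12\sigma$ in any ball of radius $\sigma\geq\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an initial interval on which $d(\beta(u),\gamma(u))\leq21$. There Lemma \ref{l:step}, with $Z=Z'=X$, shows that $X$ follows $\beta$ at all scales up to $10$. Lemma \ref{l:gamma} and (\ref{e:close}), with $\sigma=5$, then improve $21$ to $20$. This proves (1) by continuity.

For (2), let $u_1<u_2$ and let $S$ be the set for $\beta$ at scale $a$ and time $u_1$. For $y\in S$,
\[
h(y_{u_2})-h(y_{u_1})=u_2-u_1-\int_{u_1}^{u_2}\phi(y_u)\,du\,.
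\]
The left side is within $4a$ of $h(\beta(u_2))-h(\beta(u_1))$. By (\ref{e:vol}) and Proposition \ref{p:approx}(4), $\fint_S\phi(y_u)\,dy\leq C\fint_{B_{2a}(\beta(u))}\phi\leq C\kappa a^{2-n}$. Averaging over $S$ gives the inequality, and $\kappa a^{2-n}\leq\tau\rho^{1-n}\leq A^{-2}$ by (\ref{e:small}). Part (3) follows from (2) with $a=\rho$, since $h$ is $1$-Lipschitz.
\end{proof}

In particular, (\ref{e:close}) gives for $x,y\in E$
\begin{equation}\label{e:lip}
d(\Phi_Tx,\Phi_Ty)\leq4\,d(x,y)\,,\qquad d(\Phi_Tx,\gamma(T))\leq4\max\{\rho,d(x,\gamma(0))\}\,.
\end{equation}

\begin{lemma}\label{l:strain}
Let $\chi\geq0$ be a Borel function vanishing outside $B$. Then
\begin{equation}\label{e:strain}
\int\chi\,G^2\leq C\tau v\,\sup_\beta\int\chi(\beta(u))\,du\,,
\end{equation}
where the supremum is over all stopped trajectories. Consequently, for $z\in B_4(\gamma(0))$,
\begin{equation}\label{e:morrey}
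\fint_{B_\sigma(z)}G^2\leq C\tau\sigma^{1-n}\quad\text{for }\rho\leq\sigma\leq1\,,\qquad\text{and}\qquad E\cap B_\rho(z)\neq\emptyset\,.
\end{equation}
\end{lemma}

\begin{proof}
On $B$ we have $G(x)^2\leq T\int_0^{T_x}\cM^2(\Phi_ux)\,du$. The substitution $y=\Phi_ux$ gives
\[
\int\chi\,G^2\leq CT\int_{U_{21}}\cM^2(y)\int_{D_y}\chi(\Phi_{-u}y)\,du\,dy\,,
\]
where $D_y$ is the set of $u\geq0$ such that $x=\Phi_{-u}y$ lies in $B$ and $u\leq T_x$. For each $u^*\in D_y$, the arc $\{\Phi_{-u}y:0\leq u\leq u^*\}$ is part of a stopped trajectory. Letting $u^*$ tend to $\sup D_y$, we see that the inner integral is at most the supremum in (\ref{e:strain}). Now use (\ref{e:max}).

The bound in (\ref{e:morrey}) is the case $\chi=1_{B_\sigma(z)}$, by Lemma \ref{l:traj}(3) and (\ref{e:tube}). For $\sigma=\rho$ it is at most $CA^{-2}<\epsilon^2$, so $E$ meets $B_\rho(z)$.
\end{proof}

\subsection{Distortion of distances}

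We now come to the central estimate. It replaces the constant $4$ in (\ref{e:lip}) by $1$, at the price of an additive error.

\begin{proposition}\label{p:distortion}
If $x,y\in E\cap B_2(\gamma(0))$, then $d(\Phi_Tx,\Phi_Ty)\leq d(x,y)+C\rho$.
\end{proposition}

Fix such $x$ and $y$, and let $f=d(\Phi_Tx,\cdot)$. By (\ref{e:lip}), the restriction of $f\circ\Phi_T$ to $E$ extends to a $4$-Lipschitz function $F$ on $M$. We have to bound $F(y)-F(x)$. In the following lemma, the point is that the term linear in $G$ vanishes in the directions $\pm X$.

\begin{lemma}\label{l:pointwise}
At almost every point of $M$, for every tangent vector $V$ and either sign,
\[
2\langle\nabla F,V\rangle\leq1+|V|^2+\phi+6\,G\,|V\mp X|+CG^2\,.
\]
\end{lemma}

\begin{proof}
We first show that almost everywhere
\begin{equation}\label{e:gradF}
|\nabla F|^2\leq1+\phi+6\,G\,|\nabla F\mp X|+CG^2\,.
\end{equation}
Outside $E$ this holds because $G=\epsilon$ and $|\nabla F|\leq4$. Let $z\in E$ be such that $f$ is differentiable at $\Phi_Tz$, and put $\xi(u)=\nabla(f\circ\Phi_{T-u})(\Phi_uz)$. Then $\xi(0)=\nabla F(z)$ and $|\xi(T)|\leq1$. Along the trajectory,
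\[
\nabla_u\xi=-H\xi\,,\qquad\nabla_uX=HX\,,\qquad \frac d{du}\big(|\xi|^2+|X|^2\big)=-2H(\xi-X,\xi+X)\,.
\]
Since $\int_0^T|H|\,du\leq G(z)<\frac12$, we have $|\xi|\leq2$ and $|\xi\mp X|(u)\leq|\xi\mp X|(0)+3G$. Integrating the last identity, we find that at $u=0$
\[
|\xi|^2+|X|^2\leq2+6G\,\big(|\xi\mp X|+3G\big)\,,
\]
which is (\ref{e:gradF}). To finish, write $2\langle\nabla F,V\rangle=|\nabla F|^2+|V|^2-|\nabla F-V|^2$ and use $6G|\nabla F-V|\leq9G^2+|\nabla F-V|^2$.
\end{proof}

Next we choose the width. This is the only step that distinguishes among dimensions $n\geq3$. For $1\leq\xi\leq3/\rho$ let
\[
W(\xi)=\xi^{2/5}+
\begin{cases}
\rho^{1/10}\,\xi^{3/5}& n=3\,,\\
(\xi/|\log\rho|)^{1/2}& n=4\,,\\
0& n\geq5\,.
\end{cases}
\]
In all cases $\xi^{2/5}\leq W\leq C\xi^{1/2}$, $0<W'\leq C$, $W(2\xi)\leq2W(\xi)$, and $\int_1^{3/\rho}(W')^2\leq C$. The quantities $\xi W^{2-n}$ and $\int_1^{3/\rho}W^{2-n}$ are at most $C\rho^{-1/2}$, $C|\log\rho|^2$ and $C$ in the three respective cases. By (\ref{e:omega}), each of these bounds is at most $C\rho^{n-1}/\tau$.

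Let $d=d(x,y)$, and let $c:[0,d]\to B_4(\gamma(0))$ be a minimizing geodesic from $x$ to $y$. Apply Lemma \ref{l:velocity} to $c$ with
\[
w(s)=\rho\,W\big(1+\min\{s,d-s\}/\rho\big)\,.
\]
Then $\rho\leq w\leq C\sqrt\rho$ and $w(0)=w(d)\leq2\rho$. The properties of $W$ and the bound $\kappa\leq\tau/\rho$ give
\begin{equation}\label{e:width}
\int_0^d(\Lambda-1)\,ds\leq C\rho\,,\qquad\int_0^dw^{2-n}ds\leq\frac{C\rho^2}\tau\,,\qquad\kappa\,(\rho+s)\,w(s)^{2-n}\leq C\rho\quad\text{for }s\leq\frac d2\,.
\end{equation}
We measure the angle between the moving measure and the flow by the function $\theta\geq0$ defined by
\begin{equation}\label{e:theta}
\theta(s)^2=1+\Lambda(s)-2\,\Big|\frac d{ds}\int h\,d\mu_s\Big|\ \geq\ \min_\pm\int|V_s\mp X|^2\,d\mu_s\,.
\end{equation}
Note that $\theta\leq C$. The next lemma says that $c$ can stay near a trajectory for long only if this angle is small.

\begin{lemma}\label{l:angle}
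Let $\beta$ be a stopped trajectory and $k\geq0$ an integer. Let $I_\beta$ be the set of $s\in[0,d]$ such that $2^kw(s)\leq1$ and $\beta$ meets $B_{2^kw(s)}(c(s))$. Then
\[
\int_{I_\beta}\frac{\theta^2}{2^kw}\,ds\leq C\,(1+k)\,.
\]
\end{lemma}

\begin{proof}
By symmetry we may replace $I_\beta$ by $I_\beta\cap[0,d/2]$, where $w$ is increasing. For $j\geq0$ put $\ell_j=2^j\rho$ and $I^j=\{s\in I_\beta:\ell_j\leq\rho+s<2\ell_j\}$. On $I^j$ the function $w$ varies by a factor of at most $2$.

Let $s_1<s_2$ lie in $I_\beta$, with $s_2\in I^j$, and put $\sigma=2^kw(s_2)$. Then
\begin{equation}\label{e:sigma}
2^k\,2^{2j/5}\rho\leq\sigma\leq C\,2^k\,2^{-j/2}\ell_j\,.
\end{equation}
Choose points $z_i$ on $\beta$ with $d(z_i,c(s_i))<\sigma$. Note that $d(z_1,z_2)\leq C2^k\ell_j$. On $M\times M$ consider the nonnegative $4$-Lipschitz function
\[
D(y_1,y_2)=d(y_1,y_2)\mp\big(h(y_2)-h(y_1)\big)\,,
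\]
with the sign for which $D(z_1,z_2)=d(z_1,z_2)-|h(z_2)-h(z_1)|$. By (\ref{e:theta}), (\ref{e:width}) and Proposition \ref{p:approx}(4),
\begin{equation}\label{e:thetaD}
\int_{s_1}^{s_2}\theta^2\,ds\leq2D(c(s_1),c(s_2))+C\rho\,.
\end{equation}
Apply Lemma \ref{l:traj}(2) with $a=2^{-j/(5n)}w(s_2)\in[\rho,\frac12]$. Since $\beta$ has speed at most one, (\ref{e:width}) and (\ref{e:sigma}) give
\begin{equation}\label{e:Dz}
D(z_1,z_2)\leq4a+C\kappa a^{2-n}\,2^k\ell_j\leq4a+C\,2^{j/5}2^k\rho\leq C\,2^{-j/(5n)}\sigma\,.
\end{equation}
In particular $D(c(s_1),c(s_2))\leq C\sigma$. Letting $s_1,s_2$ tend to the two ends of $I^j$ in (\ref{e:thetaD}), we see that each $I^j$ contributes at most $C$ to the integral.

To sum over $j$ we need a gain. Let $j_0$ be the first index with $I^{j_0}\neq\emptyset$. By (\ref{e:sigma}), all but $C(1+k)$ of the indices $j\geq j_0$ satisfy
\[
j\geq j_0+2\qquad\text{and}\qquad 2^kw\leq2^{-j/4}\ell_j/100\quad\text{on }I^j\,.
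\]
For such $j$ take $s_1\in I^{j_0}$ and $s_2\in I^j$, so that $s_2-s_1\geq\ell_j/2$. On the ball of radius $4\sigma$ about $(c(s_1),c(s_2))$ in $M\times M$ we have $d(y_1,y_2)\geq\ell_j/4$. So $\Delta D\leq C/\ell_j$ there, by Laplacian comparison in each variable and Proposition \ref{p:approx}(1). Apply Lemma \ref{l:AG} in dimension $2n$, with radii $\delta_j\sigma$ and $2\sigma$, where $\delta_j=2^{-j/(10n^2)}$. Using (\ref{e:Dz}) we get
\[
D(c(s_1),c(s_2))\leq4\delta_j\sigma+C\,\delta_j^{2-2n}\big(2^{-j/(5n)}\sigma+\sigma^2/\ell_j\big)\leq C\delta_j\sigma\,.
\]
Also $\rho\leq\delta_j\sigma$ by (\ref{e:sigma}). Letting $s_2\to\sup I^j$ in (\ref{e:thetaD}) shows that $I^j$ contributes at most $C\delta_j$. Since $\sum_j\delta_j\leq C$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:distortion}]
By (\ref{e:gauss}), $\int F\,d\mu_0$ and $\int F\,d\mu_d$ are within $C\rho$ of $F(x)$ and $F(y)$. Lemmas \ref{l:velocity} and \ref{l:pointwise}, with (\ref{e:theta}), therefore give
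\begin{equation}\label{e:total}
2\big(F(y)-F(x)\big)\leq C\rho+\int_0^d\Big[1+\Lambda+\int(\phi+CG^2)\,d\mu_s+6\,\theta\,\Big(\int G^2d\mu_s\Big)^{1/2}\Big]ds\,.
\end{equation}
By (\ref{e:width}), $\int_0^d(1+\Lambda)\leq2d+C\rho$. For the other terms we use the upper bound in (\ref{e:gauss}). Since $\phi,G\leq1$, the indices with $2^kw>1$ contribute at most $Cw^4\leq C\rho^2$. So by Proposition \ref{p:approx}(4) and (\ref{e:morrey}),
\[
\int(\phi+CG^2)\,d\mu_s\leq C\big(\kappa w^{2-n}+\tau w^{1-n}+\rho^2\big)\leq C\,\frac\tau\rho\,w^{2-n}+C\rho^2\,.
\]
By (\ref{e:width}), the integral of this over $[0,d]$ is at most $C\rho$.

For the last term, write $\int G^2d\mu_s\leq C\Sigma(s)+C\rho^2$, where
\[
\Sigma(s)=\sum_{k:\,2^kw(s)\leq1}e^{-2^k}\fint_{B_{2^kw(s)}(c(s))}G^2\,.
\]
Consider the functions
\[
\chi_k(z)=\int_{\{2^kw\leq1\}}\frac{\theta(s)^2}{(2^kw(s))^2}\,1_{B_{2^kw(s)}(c(s))}(z)\,ds\,,
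\]
which vanish outside $B$. By Lemmas \ref{l:traj}(3) and \ref{l:angle}, $\int\chi_k(\beta(u))\,du\leq C(1+k)$ for every stopped trajectory. So (\ref{e:tube}) and (\ref{e:strain}) give
\[
\int_0^d\theta^2w^{n-2}\,\Sigma\,ds\leq\frac Cv\sum_ke^{-2^k}\int\chi_k\,G^2\leq C\tau\,.
\]
By Cauchy--Schwarz and (\ref{e:width}),
\[
\int_0^d\theta\,\Big(\int G^2d\mu_s\Big)^{1/2}ds\leq C\Big(\tau\int_0^dw^{2-n}ds\Big)^{1/2}+C\rho\leq C\rho\,.
\]
Thus (\ref{e:total}) yields $d(\Phi_Tx,\Phi_Ty)=F(y)-F(x)\leq d+C\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:proof}

\begin{proof}[Proof for $n\geq3$]
This section has used only Proposition \ref{p:approx} and the bounds for $\Delta b$ and $\Hess b$ on $\gamma$. These are unchanged if we replace $\gamma(u)$, $b$, $h^\sigma$ by $\gamma(T-u)$, $-b$, $-h^\sigma$. So all of the above applies also to $\Phi_{-T}$, with a good set $E'\subset B_5(\gamma(T))$. Goodness depends only on the integral of $\cM$ over the trajectory. Hence, when $x\in B$ and $\Phi_Tx\in B_5(\gamma(T))$, we have $x\in E$ if and only if $\Phi_Tx\in E'$.

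Let $\mathcal R$ be the set of pairs $(x,\Phi_Tx)$ with $x\in E\cap B_2(\gamma(0))$ and $\Phi_Tx\in E'\cap B_2(\gamma(T))$. Proposition \ref{p:distortion}, applied in both directions, shows that $\mathcal R$ has distortion at most $C\rho$. By (\ref{e:morrey}) and (\ref{e:lip}) there is $o\in E\cap B_\rho(\gamma(0))$, and $d(\Phi_To,\gamma(T))\leq4\rho$. Comparing with $o$, we see that each $x\in E\cap B_{3/2}(\gamma(0))$ satisfies
\[
d(\Phi_Tx,\gamma(T))\leq d(x,\gamma(0))+C\rho<2\,,
\]
and so occurs in $\mathcal R$. The symmetric statement holds for $E'$. By (\ref{e:morrey}), every point of the two unit balls is within $\rho$ of the corresponding good set. It follows that the pairs in $B_1(\gamma(0))\times B_1(\gamma(T))$ within $C\rho$ of $\mathcal R$ form a correspondence. It contains the pair of centers and has distortion at most $C\rho$. This proves (\ref{e:goal}).
\end{proof}

For surfaces the sectional curvature is bounded below, and we argue with gradient flows of semiconcave functions, in the manner of Petrunin \cite{P1}. Recall from \cite{P2} that a $\lambda$-concave Lipschitz function has a gradient flow, that its time $u$ map is $e^{\lambda u}$-Lipschitz, and that its velocity is a supergradient of the function.

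\begin{proof}[Proof for $n=2$]
By hessian comparison, $b$ and $-b^+$ are $C\kappa$-concave. Their gradient flows $\Psi_u$ and $\Psi'_u$ are $e^{C\tau}$-Lipschitz for $u\leq T$, and move along $\gamma$ at unit speed in opposite directions. The function $b-b^+$ is nonnegative, $C\kappa$-concave, and zero on $\gamma([0,T])$. So it is at most $C\kappa$ on $U_{10}$. Following a geodesic for unit time against a supergradient, we conclude that its supergradients have norm at most $C\kappa$ on $U_{10}$.

Let $x\in B_1(\gamma(0))$, and put $x_u=\Psi_{T-u}x$ and $y_u=\Psi'_u\Psi_Tx$, so that $x_0=y_0$. For almost every $u$, the velocity of $x_u$ is within $C\kappa$ of a supergradient of $-b^+$. The first variation formula and semiconcavity give
\[
\frac d{du}d(x_u,y_u)\leq C\kappa\,d(x_u,y_u)+C\kappa\,.
\]
Hence $d(x,\Psi'_T\Psi_Tx)\leq C\tau$. Likewise $d(y,\Psi_T\Psi'_Ty)\leq C\tau$ for $y\in B_1(\gamma(T))$. So $\Psi_T$ and $\Psi'_T$ exchange the centers, are $e^{C\tau}$-Lipschitz, and are inverse to each other up to $C\tau$. This gives (\ref{e:goal}).
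\end{proof}

\section{Examples}\label{s:examples}

In this section we prove Theorem \ref{t:sharp}. The notation of Sections \ref{s:heat} and \ref{s:GH} is no longer in force, and $m=n-1\geq2$. The manifolds are thin cylinders $\RR\times\Sn^m$ whose cross section runs through a path of metrics with positive Ricci curvature. We first show that the time needed to traverse such a path is controlled by an \emph{average} over the cross section. We then construct paths for which this average is small but the diameter changes by a comparatively large amount.

\subsection{From paths of metrics to manifolds}

For a metric $N^2dt^2+g_t$, with unit normal $\nu=N^{-1}\partial_t$ and shape operator $S=\frac1{2N}g_t^{-1}\partial_tg_t$, we have for $Z$ tangent to a slice
\begin{equation}\label{e:ricci}
\begin{aligned}
\Ric(\nu,\nu)&=-\nu(\tr S)-|S|^2-N^{-1}\Delta N\,,\\
\Ric(\nu,Z)&=(\dv S-d\tr S)(Z)\,,\\
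\Ric(Z,Z)&=\Ric_{g_t}(Z,Z)-\big\langle(N^{-1}\partial_tS+(\tr S)S)Z,Z\big\rangle-N^{-1}\Hess N(Z,Z)\,.
\end{aligned}
\end{equation}
The operators $\Delta$, $\dv$, $d$ and $\Hess$ here are those of the slice.

Let $g_u$, $0\leq u\leq1$, be a smooth path of metrics with $\Ric>0$ on $\Sn^m$. Define
\[
A=\tfrac12g_u^{-1}\partial_ug_u\,,\qquad J=\dv A-d\tr A\,,\qquad\cE=\max_u\fint_{(\Sn^m,g_u)}\big(|A|^2+\Ric^{-1}(J,J)\big)\,.
\]
Let $Y_0=(\Sn^m,g_0)$, and let $Y_1$ be $(\Sn^m,g_1)$ rescaled to have the same volume as $Y_0$. Paths of cross sections also underlie the examples of \cite{CN} and \cite{CN2}. In the next lemma we choose $N$ so that only the average $\cE$ matters.

\begin{lemma}\label{l:realize}
Suppose that $\cE\leq\tau/36$. For all small $r$ there is a complete metric on $\RR\times\Sn^m$ with $\Ric\geq-1$, and a line $\gamma$, with the following property. As $r\to0$, the balls $B_{5r}(\gamma(0))$ and $B_{5r}(\gamma(\tau))$, rescaled by $r^{-1}$, subconverge to balls of radius $5$ in $\RR\times Y_0$ and $\RR\times Y_1$.
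\end{lemma}

\begin{proof}
Choose a smooth $u:\RR\to[0,1]$ with $u=0$ for $t\leq\tau/4$, $u=1$ for $t\geq3\tau/4$, and $|\dot u|\leq3/\tau$. Choose a smooth concave function $\chi$, linear outside a compact set, with $|\chi'|\leq\frac12$ and $\chi=t(\tau-t)/(4\tau)$ on $[0,\tau]$. Let $\hat g_t$ be the multiple of $g_{u(t)}$ with volume $e^{\chi(t)}\Vol Y_0$, and define $\hat A$, $\hat J$ for this path as above. Then $\hat A-\dot uA$ is a multiple of the identity depending only on $t$, so $\hat J=\dot uJ$. Put
\[
Q=\partial_t\tr\hat A+|\hat A|^2+2\Ric_{\hat g_t}^{-1}(\hat J,\hat J)\,,\qquad\bar Q(t)=\fint_{(\Sn^m,\hat g_t)}Q\,.
\]
Differentiating the volume twice gives $\fint(\partial_t\tr\hat A+(\tr\hat A)^2)=\chi''+(\chi')^2$. Also $|\hat A|^2-(\tr\hat A)^2$ is at most the squared norm of the trace free part of $\hat A$, and hence at most $\dot u^2|A|^2$. Therefore
\[
\bar Q\leq\chi''+(\chi')^2+2\dot u^2\cE\leq\tfrac14\,.
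\]
On each slice solve $\Delta_{\hat g_t}U=\bar Q-Q$ with $\fint U=0$. The function $U$ is smooth, and it vanishes for $t\notin[0,\tau]$. Consider the complete metric
\[
(1+r^2U)^2dt^2+r^2\hat g_t\,.
\]
By (\ref{e:ricci}), up to an error $O(r^2)(y^2+\hat g_t(Z,Z))$ that is uniform in $t$, its Ricci curvature on the vector $y\nu+Z$ equals
\[
y^2\big(2\Ric_{\hat g_t}^{-1}(\hat J,\hat J)-\bar Q\big)+2y\hat J(Z)+\Ric_{\hat g_t}(Z,Z)\ \geq\ -\tfrac14y^2+\tfrac12\Ric_{\hat g_t}(Z,Z)\,.
\]
The Ricci curvatures of the $\hat g_t$ have a common positive lower bound. So $\Ric\geq-1$ for small $r$.

The manifold has two ends, so it contains a line $\gamma$ running from $t=-\infty$ to $t=+\infty$. Normalize it so that $\gamma(0)$ lies in the slice $t=0$. As $r\to0$ the distance function converges uniformly to $|t-t'|$, so the $t$-coordinate of $\gamma(\tau)$ tends to $\tau$. The slices at $t=0$ and $t=\tau$, rescaled by $r^{-1}$, are $Y_0$ and $Y_1$. The convergence of the balls follows.
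\end{proof}

Our cross sections are modifications of the spindle
\[
ds^2+f(s)^2g_{\Sn^{m-1}}\,,\qquad f=a\sin s\,,\qquad a=\tfrac1{10}\,,\qquad0\leq s\leq\pi\,.
\]
The following lemma shows that a change of diameter is seen, at a linear rate, by balls in the cylinder.

\begin{lemma}\label{l:detect}
Let $Y_0$ and $Y_1$ have diameter at most $4$. Suppose that the Riemannian manifold $Y_0$ contains the band $\{|s-\frac\pi2|\leq\frac12\}$ of the spindle, and that some meridian of the band extends to a minimizing geodesic $c$ of length $D$. If $B^i$ is any ball of radius $5$ in $\RR\times Y_i$, then
\[
D-\diam Y_1\leq C\,d_{GH}(B^0,B^1)\,.
\]
\end{lemma}

\begin{proof}
Let $\delta>2d_{GH}(B^0,B^1)$. We may assume $\delta\leq1$. As $B^0$ contains a slice, there is a map $\iota:Y_0\to\RR\times Y_1$ with distortion at most $\delta$. Let $\zeta$ be its $\RR$-component. For $0\leq\vartheta\leq1$ consider the expression
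\[
(1-\vartheta)\,d(x,z)^2+\vartheta\,d(z,y)^2-\vartheta(1-\vartheta)\,d(x,y)^2\,.
\]
It is nonnegative in every metric space and additive under products. In $\RR$ it equals $|z-(1-\vartheta)x-\vartheta y|^2$. It vanishes when $z$ is the point at fraction $\vartheta$ of a minimizing geodesic from $x$ to $y$. Hence, along every minimizing geodesic of $Y_0$, the function $\zeta$ is within $C\sqrt\delta$ of the affine function with the same end values.

Take a great circle of $\Sn^{m-1}$ through the direction of $c$. Away from the poles, the totally geodesic surface of the spindle over this circle is covered ten to one by the unit sphere, and both longitudes $0$ and $\pi$ map to the meridian of $c$. Consider the great circle of the unit sphere that crosses longitude $0$ perpendicularly at $s=\frac\pi2-\frac14$. It projects to a closed geodesic of length $2\pi$ in $\{|s-\frac\pi2|\leq\frac14\}$. This geodesic passes, half a period apart, through the two points of $c$ with $s=\frac\pi2\pm\frac14$.

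Divide it into a fixed even number of equal arcs, so short that any two consecutive ones form a minimizing geodesic. The second differences of $\zeta$ at the division points are $O(\sqrt\delta)$, and the first differences sum to zero. So the values of $\zeta$ at the two points of $c$ differ by $O(\sqrt\delta)$. As $\zeta$ is almost affine on $c$, the same holds at the endpoints of $c$. Therefore $(D-\delta)^2\leq(\diam Y_1)^2+C\delta$. Since $1\leq D\leq4$, the lemma follows.
\end{proof}

\subsection{Example: the exponent is at most $\frac1{n-1}$}\label{ss:cap}

Here we round off the tips of the spindle at a small scale $\lambda$ and push one of them inward. For $N=N(s)$, the metric $N^2ds^2+f^2g_{\Sn^{m-1}}$ has sectional curvatures
\[
N^{-2}+N^{-3}N'\cot s\qquad\text{and}\qquad f^{-2}\big(1-a^2N^{-2}\cos^2s\big)
\]
on planes containing, respectively orthogonal to, $\partial_s$. Fix a smooth function $N_*$ equal to $a$ on $[0,1]$ and to $1$ on $[4,\infty)$, with $N_*'>0$ in between. Put
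\[
N_\lambda(s)=N_*(s/\lambda)\,N_*((\pi-s)/\lambda)\,.
\]
The choice $N=N_\lambda$ gives a positively curved metric on $\Sn^m$ that is round, and hence smooth, near the poles.

Fix a smooth nonzero $\psi\geq0$ supported in $[2,3]$, with $|\psi'|\leq N_*'/2$. Let $g_u$ be the metric with $N=N_\lambda-u\psi(s/\lambda)$. These metrics are positively curved. They differ only on $\{2\lambda\leq s\leq3\lambda\}$, a set of volume at most $C\lambda^m$, and there
\[
\Ric\geq C^{-1}\lambda^{-2}\,,\qquad|A|\leq C\,,\qquad|J|\leq C\lambda^{-1}\,.
\]
The total volume is at least $C^{-1}$. Hence $\cE\leq C\lambda^m$, and $Y_1$ is obtained from $g_1$ by a scaling factor $1+O(\lambda^m)$. The diameter of $g_u$ is the length $\int_0^\pi N\,ds$ of a meridian, and meridians are minimizing. So $D-\diam Y_1\geq C^{-1}\lambda$.

Given a small $\tau$, take $\lambda=C^{-1}\tau^{1/m}$ so that $\cE\leq\tau/36$. Lemmas \ref{l:realize} and \ref{l:detect} then prove Theorem \ref{t:sharp} for $n=3$ and for $n\geq5$.

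\subsection{Example: the logarithm in dimension four}

Now let $m=3$. This time we shorten a single meridian by the same amount on each of about $|\log\lambda|$ dyadic scales. To make room for the perturbation, we first arrange that $\Ric\geq C^{-1}s^{-2}$ near this meridian while keeping it minimizing. Below, $\epsilon$ and then $\epsilon'$ are small fixed constants, and $\lambda\to0$.

\medskip\noindent\emph{The metric $g_0$.}
Fix $z_0\in\Sn^2$. On $\Sn^2$ put
\[
x=1-\cos d(z_0,\cdot)\,,\qquad\mu=\lambda^4\,,\qquad q=\mu\log(1+x/\mu)\,.
\]
From $|\nabla x|^2=x(2-x)$ and $\Hess x=(1-x)g_{\Sn^2}$ one computes
\begin{equation}\label{e:q}
0\leq q\leq\lambda^3\,,\qquad|\nabla q|^2\leq2\min\{q,\mu\}\,,\qquad|\Hess q|\leq C\,,\qquad\Delta q=\frac{\mu^2(2+\mu)}{(\mu+x)^2}-\mu\,.
\end{equation}
In particular $\Delta q\geq-\mu$ everywhere, and $\Delta q\geq\frac14$ where $x\leq\mu$.

Let $\chi(s)$ be a cutoff function supported in $[\lambda/2,1]$, equal to $1$ on $[\lambda,\frac12]$, nondecreasing on $[0,\lambda]$, and with $|s^i\chi^{(i)}|\leq C$ for $i\leq3$. Put
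\[
\beta=-\epsilon s\chi\,,\qquad y=\beta'+4\beta^2/f^2\,,\qquad N=N_{\lambda^7}+y\,q\,,\qquad g_0=N^2ds^2+f^2g_{\Sn^2}\,.
\]
For small $\epsilon$ we have $y\leq-\epsilon\chi/2$ when $s\leq\frac12$, and $|s^iy^{(i)}|\leq C\epsilon$ for $i\leq2$.

Outside $\{\lambda/2\leq s\leq1\}$, the metric is the rounded spindle of Subsection \ref{ss:cap}. Inside this set $N=1+yq$, and (\ref{e:ricci}) and (\ref{e:q}) give, for a unit vector $Z$ tangent to $\Sn^2$,
\begin{align*}
\Ric(\nu,\nu)&=\frac2{N^2}+\frac{2y'q\cot s}{N^3}-\frac{y\,\Delta q}{Nf^2}=2+O(\lambda)-\frac{y\,\Delta q}{Nf^2}\ \geq\ 1\,,\\
|\Ric(\nu,Z)|&=N^{-2}\,|Z(N)|\cot s\leq C\lambda^2s^{-2}\leq C\lambda s^{-1}\,,\\
\Ric(Z,Z)&\geq(99-C\epsilon)\,s^{-2}\,.
\end{align*}
For the first line, the last term is at least $-C\lambda^2$ when $s\leq\frac12$ and is $O(\epsilon)$ when $s\geq\frac12$. For the third, the spindle has $\Ric(Z,Z)\geq99s^{-2}$, and in the coordinates $(\log s,z)$ the coefficients of $s^{-2}g_0$ differ from those of the spindle by $O(\epsilon)$ in $C^2$. We now fix $\epsilon$. It follows that $\Ric>0$ everywhere, and that
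\begin{equation}\label{e:room}
\Ric\geq C^{-1}s^{-2}\qquad\text{on }\ \Omega=\{\lambda\leq s\leq\tfrac12,\ x\leq\mu\}\,.
\end{equation}

Let $c$ be the meridian through $z_0$. To see that it is minimizing, consider the function $\int_0^sN_{\lambda^7}+\beta q$. Its gradient has norm one off the support of $\beta$. On that support, with $e=\beta^2q/f^2$, the squared norm is
\[
\Big(1-\frac{4e}N\Big)^2+\frac{\beta^2|\nabla q|^2}{f^2}\leq1-\frac{4e}N+2e\leq1\,.
\]
The function increases at unit rate along $c$. So $c$ minimizes between the poles, and its length is $D\geq\pi-8\lambda^7$.

\medskip\noindent\emph{The path $g_u$.}
Let $\eta=\lambda^6$. Let $\chi_1(s)$ be a cutoff function supported in $[\lambda,\frac12]$, equal to $1$ on $[2\lambda,\frac14]$, with $|s^i\chi_1^{(i)}|\leq C$ for $i\leq2$. Fix a smooth $\psi\geq0$ with $\psi(0)=1$ and $\psi=0$ on $[1,\infty)$. Define
\[
\varphi=\epsilon'\,\chi_1(s)\,\frac\eta s\,\psi\Big(\frac{sx}\eta\Big)\,,\qquad g_u=e^{-2u\varphi}N^2ds^2+e^{2u\varphi}f^2g_{\Sn^2}\,.
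\]
On the support of $\varphi$ we have $x\leq\eta/s\leq\mu$, so this support lies in $\Omega$. Since $|\nabla x|^2\leq2\eta/s$ there, $\varphi$ is $O(\epsilon')$ in $C^2$ in the coordinates $(\log s,z)$. Thus the Ricci curvature changes by $O(\epsilon's^{-2})$. For small $\epsilon'$, each $g_u$ has $\Ric>0$ and satisfies (\ref{e:room}).

The two exponents in $g_u$ are chosen so that the large derivatives of $\varphi$ along $\Sn^2$ drop out of $J$. Indeed $A=\varphi\,(\mathrm{Id}-2\nu\otimes\nu)$ and $\tr A=\varphi$, so
\[
J=-2\dv(\varphi\,\nu\otimes\nu)=-2\big(\nu(\varphi)+\varphi\dv\nu\big)\nu-2\varphi\,\nabla_\nu\nu\,.
\]
Hence $|A|\leq C\eta/s$ and $|J|\leq C\eta/s^2$. The support of $\varphi$ meets each level set of $s$ in area at most $C\eta s$. With (\ref{e:room}) this gives
\[
\cE\leq C\int_\lambda^{1/2}\frac{\eta^2}{s^2}\,\eta s\,ds\leq C\eta^3|\log\lambda|\,,\qquad|\Vol g_1-\Vol g_0|\leq C\eta^2\,.
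\]

\medskip\noindent\emph{The diameter of $g_1$.}
Let $\tilde g\geq g_1$ be the singular metric obtained by replacing $N_{\lambda^7}$ by $1$. In $\tilde g$ the length of $c$ is
\[
\int_0^\pi e^{-\varphi(s,z_0)}\,ds\leq\pi-C^{-1}\eta|\log\lambda|\,.
\]
The metric $\tilde g$ is within a factor $1+o(1)$ of the spindle. So a point $(s,z)$ is within $\frac12\min\{s,\pi-s\}$ of $c(s)$, and this is at most the length of either of the two arcs into which $c(s)$ cuts $c$. Joining two given points to $c$ in this way, and then following $c$, shows that the diameter of $\tilde g$ is at most the length of $c$. Since $\lambda^7$ and $\eta^2$ are $o(\eta)$, we conclude that
\[
D-\diam Y_1\geq C^{-1}\eta|\log\lambda|\,.
\]

Given a small $\tau$, choose $\lambda$ so that $\tau=C\eta^3|\log\lambda|$, with $C$ large enough that $\cE\leq\tau/36$. Then $|\log\lambda|$ is comparable to $|\log\tau|$, and
\[
\eta|\log\lambda|\geq C^{-1}\tau^{1/3}|\log\tau|^{2/3}\,.
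\]
Lemmas \ref{l:realize} and \ref{l:detect} now give Theorem \ref{t:sharp} for $n=4$, which completes its proof.

\end{document}
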